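\documentclass{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BL{\mathbb L}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\p{\mathfrak p}
\def\Res{\operatorname{Res}}
\def\res{\operatorname{res}}
\def\tr{\operatorname{tr}}
\def\hol{\operatorname{hol}}
\def\Hom{\operatorname{Hom}}
\def\Int{\operatorname{int}}
\def\Sym{\mathrm{Sym}}
\def\sminus{\smallsetminus}
\def\hup{\lceil h\rceil}
\def\hdown{\lfloor h\rfloor}

\begin{document}

\title{On solvable knots which bound no grope}
\author{Claude}
\date{Autonomous unpublished manuscript}

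\begin{abstract}
For every half-integer $h\ge 3.5$ we construct infinitely many independent $h$-solvable knots which do not bound a grope of height $h+2$ in the 4-ball. Hence the grope filtration and the solvable filtration of the knot concordance group are different. Our knots even bound Whitney towers of height $h+2$.

The examples come from clasper surgery on slice knots, and they are detected by a residue of a tree with beads.
\end{abstract}

\maketitle

\section{A question about gropes}
\label{sec.question}

We begin with a theorem of Cochran, Orr and Teichner \cite[Thm.~8.11]{COT}: a knot which bounds a grope of height $h+2$ in $D^4$ is $h$-solvable. Here and below, $h\in\frac12\BZ$ is nonnegative. Our question concerns the converse, so we recall the following

\begin{definition}
A {\em grope} of height~1 is a compact connected oriented surface with one boundary circle. A grope of height $h+2$ consists of such a surface $\Sigma$, with a symplectic basis of curves $\alpha_j,\beta_j$, together with gropes of height $\hup+1$ attached to the $\alpha_j$ and gropes of height $\hdown+1$ attached to the $\beta_j$. Gropes in $D^4$ are embedded and framed. That is, they come with a neighborhood which is the product of an interval and the standard thickening of the grope in $\BR^3$.
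\end{definition}

Between gropes and solvability lie the Whitney towers. A {\em Whitney tower} of integer height $k$ on a knot has $k$ layers. The first is a framed immersed disk bounded by the knot. Each further layer consists of framed immersed Whitney disks which pair the intersections within the previous layer, and whose interiors miss all earlier layers. For height $k.5$ one adds a further layer, which is allowed to meet layer $k$. The three conditions define subgroups of the knot concordance group, and by \cite[Cor.~2]{S} and \cite[Thm.~8.12]{COT} they satisfy
$$
\mathcal G_{h+2}\subset \mathcal W_{h+2}\subset \mathcal F_h .
$$
These filtrations are known to be highly nontrivial \cite{COT,CoT,CHL,Ho,J}, but the proofs do not tell them apart. Whether $\mathcal G_{h+2}=\mathcal F_h$ is recorded as unknown in \cite{J}, and Schneiderman \cite{S} suggested that a grope is a stronger requirement than a Whitney tower of the same height. For {\em links} with many components, Otto \cite{O} separated gropes from solvability by a Milnor invariant of the iterated Bing doubles of the Hopf link. A knot has no Milnor invariants, and to our knowledge neither inclusion was known to be proper for any $h$.

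\begin{theorem}\label{thm.main}
For every half-integer $h\ge3.5$ there are knots $K_p$, indexed by the odd primes, which bound smooth Whitney towers of height $h+2$, and such that no nontrivial linear combination of them bounds a grope of height $h+2$, even topologically. In particular, $\mathcal W_{h+2}/\mathcal G_{h+2}$ and $\mathcal F_h/\mathcal G_{h+2}$ have {\em infinite rank}, in both the smooth and the topological category.
\end{theorem}

Each $K_p$ is a band sum of a slice knot with iterated Bing doubles of the Hopf link. The slice knot and the bands are chosen so that the Milnor invariant of these links survives in a metabelian covering space.

\begin{remark}
The proof also excludes gropes in any homology 4-ball. It says nothing about $h\le3$, for the reason given in Remark~\ref{rem.three}.
\end{remark}

\section{A tree with beads}
\label{sec.tree}

Seifert forms, Casson--Gordon invariants and von Neumann signatures rule out a grope by ruling out solvability. We need something that distinguishes a special surface from the algebra which it induces.

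Garoufalidis and Teichner \cite{GT} met a problem of this kind when they separated minimal Seifert rank from trivial Alexander polynomial. They used a graph whose edges carry {\em beads}, subject to a holonomy relation. Claspers winding around the knot realize many bead patterns, whereas the special surfaces produce only a few. We adopt their strategy. Their 2-loop invariant is not a concordance invariant, so we replace it by a tree whose beads come from a metabelian group.

Fix $h\ge 3.5$ and put
$$
q=\hup-2,\qquad l=2^q\ge4,\qquad
c=\begin{cases}4& h\in\BZ,\\ 3& h\notin\BZ,\end{cases}\qquad m=cl .
$$
We divide $\{1,\dots,m\}$ into $c$ consecutive {\em blocks} of length $l$. We write $M(K)$ for the zero surgery on $K$ and $\pi^{(j)}$ for the derived series of a group $\pi$. The next notion is a variant of an $h$-solution.

\begin{definition}\label{def.system}
Let $Z$ be a compact connected oriented topological 4-manifold whose boundary consists of one or two zero surgeries on knots, each inducing an isomorphism on $H_1$. We call $Z$ an {\em $h$-system} if it is equipped with $\chi(Z)/2$ pairs $L_i,D_i$ of closed connected oriented surfaces, mapped to its interior, such that:
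\begin{itemize}
\item The $L_i$ are embedded, with disjoint neighborhoods $L_i\times D^2$. Let $Z_0$ be their exterior.
\item $D_i$ meets $\bigcup_j L_j$ in a single point, which is transverse, positive and lies on $L_i$.
\item The $D_i$ have disjoint images, and each can be homotoped off its own image.
\item The fundamental group of $L_i\times\{1\}$ maps into $\pi_1(Z_0)^{(\hup)}$, and that of the punctured $D_i$ maps into $\pi_1(Z_0)^{(\hdown)}$.
\end{itemize}
\end{definition}

Let $Z$ be an $h$-system with connected boundary $M$, and let $\mu\subset M$ be a meridian. With $\pi=\pi_1Z$ we set
$$
H=(\pi^{(1)}/\pi^{(2)})/\text{torsion},\qquad G=H\rtimes\langle t\rangle,\qquad U=H_1(Z,\mu;\BR G).
$$
Thus $G$ is a metabelian quotient of $\pi$ in which $\mu$ maps to $t$. The kernel $N$ of $\pi_1Z_0\to G$ contains $\pi_1(Z_0)^{(2)}$.

An element $\gamma\in N^{(j)}$ has a {\em symbol} $s(\gamma)\in U^{\otimes 2^j}$, where tensor products are over $\BR$. For $j=0$ it is the homology class of $\gamma$. For $j>0$ we write $\gamma=\prod[\gamma_k,\gamma_k']$ with $\gamma_k,\gamma_k'\in N^{(j-1)}$ and put $s(\gamma)=\sum[s(\gamma_k),s(\gamma_k')]$, where $[x,y]=x\otimes y-y\otimes x$. Likewise, a surface in the $G$-cover with standard generators $\alpha_k,\beta_k\in N^{(j)}$ has the symbol $\sum[s(\alpha_k),s(\beta_k)]$. Symbols may depend on the chosen expressions, and this will do no harm.

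Lift $L_i$ and $D_i$ to the $G$-cover so that the lifts meet. Their symbols lie in $U^{\otimes 2l}$ and $U^{\otimes(m-2l)}$. If $\rho$ denotes the cyclic shift of $m$ tensor factors, we define
\begin{equation}\label{eq.theta}
\Xi=\sum_i s(L_i)\otimes s(D_i),\qquad \Theta=\sum_{j=0}^{c-1}\rho^{jl}\,\Xi\ \in U^{\otimes m}.
\end{equation}
One should picture a sum of trees whose leaves are labelled by $U$, with $G$ supplying the beads. We now impose a holonomy relation on {\em each block separately}. That is, we take coinvariants of the diagonal action on each block, and let $\Theta(Z)$ be the image of $\Theta$ in
$$
\Lambda_Z=\big((U^{\otimes l})_G\big)^{\otimes c}.
$$
For $\xi=(\xi_1,\dots,\xi_m)\in U^m$ we define $\Theta(\xi)\in\Lambda_Z$ in the same way, starting from the tensor
$$
Y(\xi_1,\dots,\xi_{2l})\otimes Y(\xi_{2l+1},\dots,\xi_m)
$$
in place of $\Xi$. Here $Y$ is the balanced iterated bracket, as in $Y(x_1,\dots,x_4)=[[x_1,x_2],[x_3,x_4]]$.

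In the next two statements, ``contribute'' refers to any $h$-system $Z$ with connected boundary that contains the given one, and to a suitable choice of symbols.

\begin{proposition}[Gropes]\label{prop.grope}
If $K$ bounds a grope of height $h+2$, then $M(K)$ bounds an $h$-system whose surfaces contribute zero to $\Theta(Z)$.
\end{proposition}

\begin{proposition}[Realization]\label{prop.real}
Let $K^0$ be a smoothly slice knot and let $\xi_1,\dots,\xi_m\in\pi_1(S^3\sminus K^0)^{(2)}$. There is a framed link in $S^3\sminus K^0$ on which surgery turns $K^0$ into a knot $K\subset S^3$ bounding a smooth Whitney tower of height $h+2$. The trace of the surgery is an $h$-system between $M(K^0)$ and $M(K)$ whose surfaces contribute $\pm\Theta(\xi)$.
\end{proposition}

\begin{example}\label{ex.knots}
Let $R=6_2\,\#-6_2$, a fibered ribbon knot. Let $\eta$ be an element of the Alexander module of the first summand which is rationally nonzero. Choose an unlink $\eta_1,\dots,\eta_m$, null homologous in $S^3\sminus R$, with $\eta_i$ representing $(1+t)^i\eta$.

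For an odd prime $p$ let $J_p$ be a ribbon knot with Seifert matrix
$\left(\begin{smallmatrix}0&p\\p+1&0\end{smallmatrix}\right)$. Its Alexander polynomial $\Delta_p$ has the two simple roots $((p+1)/p)^{\pm1}$, so its rational Alexander module is cyclic. Tie $J_p$ into $R$ along each $\eta_i$. This satellite operation replaces a neighborhood of $\eta_i$ by a copy $X_i$ of the exterior of $J_p$, and produces a smoothly slice knot $K_p^0$.

Let $\xi_i$ be a based null homologous curve in $X_i$ which generates the rational Alexander module of $J_p$. Since $\pi_1X_i$ maps into the commutator subgroup of the knot group, $\xi_i$ lies in the second derived subgroup. We let $K_p$ be the knot given by Proposition~\ref{prop.real}.
\end{example}

\begin{proposition}[Vanishing]\label{prop.van}
Let $K^0$ be a connected sum of knots $\pm K_p^0$ in which no $p$ occurs with both signs, and single out one summand. For every $h$-system $Z$ with boundary $M(K^0)$ there is an $\BR$-linear map $\Res$ from $\Lambda_Z$ to a field such that:
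\begin{itemize}
\item $\Res\Theta(\xi)$ is nonzero for the curves $\xi$ of the chosen summand, and zero for those of every other summand.
\item $\Res\Theta(Z)=0$ for every choice of symbols.
\end{itemize}
\end{proposition}

These three propositions prove Theorem~\ref{thm.main}. Indeed, suppose that a nontrivial combination $K$ of the $K_p$ bounds a grope of height $h+2$. Let $K^0$ be the same combination of the $K_p^0$. Perform the surgeries of Proposition~\ref{prop.real}, or their mirror images, on all summands of $K^0$. Glue the trace to the system of Proposition~\ref{prop.grope} along $M(K)$. We obtain an $h$-system $Z$ with boundary $M(K^0)$ and with $\Theta(Z)=\sum\pm\Theta(\xi)$, one term for each summand. This contradicts Proposition~\ref{prop.van}.

\begin{remark}
The main difficulty is that $U$ can be much larger than the image of the homology of $M$, so that a tensor coming from $M$ might die in the coinvariants of $U$. Park and Powell \cite{PP} obtain an obstruction from triple linking numbers under the hypothesis that the Alexander module of the boundary maps onto that of the 4-manifold. We avoid such a hypothesis by using functionals with poles, which can be extended to all of $U$.

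The identity behind Proposition~\ref{prop.van} is a twisted version of the familiar principle that Milnor invariants are intersection numbers in a 4-manifold, see \cite{IO,CST}. We prove it with Chen's formal connections \cite{C} and the Chern--Simons form.
\end{remark}

\tableofcontents

\section{Gropes and systems}
\label{sec.gropes}

The construction below is essentially the one behind \cite[Thm.~8.11]{COT}. We include it because we need to keep track of the symbols.

\begin{proof}[Proof of Proposition~\ref{prop.grope} (Gropes)]
Let $\Sigma$ be the bottom surface of the grope, of genus $g$. The framing provides a neighborhood $\Sigma\times D^2$. The second stage surfaces $S_j$ and $S_j'$ meet $\Sigma\times S^1$ in curves $\alpha_j\times\{x_j\}$ and $\beta_j\times\{-x_j\}$. Let $P$ be a handlebody with boundary $\Sigma\cup D^2$ in which the $\alpha_j$ bound disjoint disks, and put
$$
W=(D^4\sminus\Sigma\times\Int D^2)\cup_{\Sigma\times S^1}(P\times S^1).
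$$
Then $\partial W=M(K)$ and $\chi(W)=2g$, and $H_1W\cong\BZ$ is generated by a meridian.

Let $L_j$ be the union of $S_j$ and the disk for $\alpha_j$ in $P\times\{x_j\}$. Cut the torus $\beta_j\times S^1$ open along $\beta_j\times\{-x_j\}$, and close up the resulting annulus with two oppositely oriented copies of $S_j'$. This is $D_j$. It meets $L_j$ once, over the point $\alpha_j\cap\beta_j$. The framing of the grope trivializes the normal bundle of $L_j$. It also shows that a parallel copy of $\beta_j$ in $\Sigma$ bounds a parallel copy of $S_j'$, which moves $D_j$ off its image. The higher stages of the grope miss all the $L_j$, and they give the last condition of Definition~\ref{def.system}.

In a lift of $D_j$, the two copies of $S_j'$ differ by a deck transformation $g_j\in G$. Using the same expressions for the curves on both copies, we get
$$
s(D_j)=\pm(1-g_j)\,s(S_j').
$$
This tensor occupies one or two whole blocks, so the corresponding term of $\Theta$ vanishes in $\Lambda_Z$.
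\end{proof}

Next we record two standard facts. The second is the self-annihilation property of \cite[Thm.~4.4]{COT}, in the unlocalized form introduced in \cite{CHL}.

\begin{lemma}\label{lem.duality}
Let $Z$ be an $h$-system with connected boundary $M$. Let $\Gamma$ be $G$ or $\langle t\rangle$, and let $\K$ be the skew field of fractions of the Ore domain $\BR\Gamma$.
\begin{enumerate}
\item[(a)] $H_*(M;\K)=0$ and $H_1(Z;\K)=0$. The lifts of the $L_i,D_i$ form a basis of $H_2(Z;\K)$ with hyperbolic intersection matrix.
\item[(b)] If two disjoint cycles $x,y$ in the $\Gamma$-cover of $M$ vanish in $H_1(Z;\BR\Gamma)$, then their equivariant linking number, an element of $\K$, lies in $\BR\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite connected complex with $b_1=1$ and a nontrivial map to a poly-(torsion-free abelian) group has $H_0=H_1=0$ over $\K$, see \cite[Section~2]{COT}. This applies to $M$ and $Z$. By duality, $M$ is acyclic and the homology of $Z$ is concentrated in degree~2, where it has dimension $\chi(Z)$. The intersection matrix of the lifts is hyperbolic by Definition~\ref{def.system}, so they form a basis.

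For (b), let $x$ and $y$ bound $\BR\Gamma$-chains $C_x$ and $C_y$ in $Z$, and let $x$ bound a $\K$-chain $C$ in $M$. The cycle $C_x-C$ has intersection numbers in $\BR\Gamma$ with all $L_i$ and $D_i$. By (a), it is homologous to an $\BR\Gamma$-combination of them. Hence its intersection number with $C_y$ lies in $\BR\Gamma$. Modulo $\BR\Gamma$ and up to sign, this number is the linking number $C\cdot y$.
\end{proof}

From now on $\K$ belongs to $\Gamma=G$. By (a), $U$ is a torsion $\BR G$-module. It is finitely generated, since up to homotopy $Z$ is built from $\mu$ with finitely many cells of positive dimension. It contains $H_1(Z;\BR G)$, since $H_1(\mu;\BR G)=0$.

\section{Clasper surgery}
\label{sec.claspers}

Join the roots of two complete binary trees of heights $\hup+1$ and $\hdown+1$. The resulting tree has $4m$ leaves. Consider a clasper of this shape in the complement of a knot, whose leaves are small $0$-framed meridians. We use two standard descriptions of surgery on such a clasper, see \cite{H,CT}.
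\begin{itemize}
\item The new knot is a band sum of the old one with a link lying in a separate ball. This link is obtained from the Hopf link by Bing doubling one component $\hup+1$ times and the other $\hdown+1$ times.
\item The surgery is equivalent to surgery on a $0$-framed Hopf link in a neighborhood of the clasper. The two components bound gropes of heights $\hup+1$ and $\hdown+1$ in this neighborhood. These gropes are disjoint except for one clasp of their bottom surfaces. All their stages have genus one, and the curves on the top stages are parallel to the leaves.
\end{itemize}
The second description arises from the surgery link of the clasper by cancelling every Hopf pair except the one on the middle edge. Cancelling that pair too gives the first.

We base the curves of the two gropes at the clasp, in such a way that the boundary of each stage is the commutator of its two curves. By routing the edges of the clasper, we can make the top curves represent any prescribed conjugates of $\mu^{\pm1}$.

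\begin{proof}[Proof of Proposition~\ref{prop.real} (Realization)]
The knot group is generated by the conjugates of $\mu^{\pm1}$. Hence we can write $\xi_i=\prod_k\xi_{i,k}$, where each factor is a double commutator $[[\,\cdot\,,\cdot\,],[\,\cdot\,,\cdot\,]]$ of such conjugates. For every multi-index $(k_1,\dots,k_m)$ take one clasper as above, whose $i$-th group of four leaves spells $\xi_{i,k_i}$. We embed these claspers disjointly, as copies of one oriented model. Let $K$ be the result of the surgery.

If a curve in $S^3$ bounds a framed disk in $D^4$, then its Bing double bounds two disks near $S^3$ which meet in two points, and the old disk becomes a Whitney disk for these points, see \cite[Section~3]{CST}. Start with the two disks of the Hopf link and iterate. In the end there is a single unpaired intersection, between disks in layers $\hup+2$ and $\hdown+2$. Adding the bands and a slice disk for $K^0$, we obtain a Whitney tower of height $h+2$ on $K$.

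Now attach 2-handles to $M(K^0)\times[0,1]$ along the Hopf links of the second description. Push the two gropes of each clasper to different levels of the collar, and cap off their bottom surfaces with the cores of the handles. We get embedded framed surfaces $L$ and $D$ which meet once, and the higher stages miss $L$. So the trace is an $h$-system. Up to a sign which depends only on the model, $s(L)\otimes s(D)$ equals
$$
Y(\xi_{1,k_1},\dots,\xi_{2l,k_{2l}})\otimes Y(\xi_{2l+1,k_{2l+1}},\dots,\xi_{m,k_m}).
$$
This expression is multilinear, so the sum over all claspers contributes $\pm\Theta(\xi)$.
\end{proof}

\section{Functionals with poles}
\label{sec.poles}

For the rest of the paper we are in the situation of Proposition~\ref{prop.van}. The letters $p$, $X_i$, $\xi_i$ refer to the chosen summand, and $\lambda=(p+1)/p$. We write $H$ additively and put $V=H\otimes\BQ$. The basis element of $\BR H$ given by $v\in H$ is denoted by $[v]$, and $F$ is the field of fractions of $\BR H$.

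For $0\ne a\in H$ choose a homomorphism $\chi:V\to\BR_{>0}$ with $\chi(a)=\lambda$. Let $\p(a)$ be the kernel of
$$
\BR H\longrightarrow\BR[V/\BQ a],\qquad [v]\mapsto\chi(v)\,[v+\BQ a].
$$
This prime ideal does not depend on $\chi$, and the involution $[v]\mapsto[-v]$ carries it to $\p(-a)$. We shall use two observations.
\begin{itemize}
\item If $0\ne f\in\p(a)$, then two points in the support of $f$ differ by a rational multiple of $a$.
\item The localization $O(a)$ of $\BR H$ at $\p(a)$ is a discrete valuation ring with uniformizer $[a]-\lambda$.
\end{itemize}
The first is clear. For the second, restrict to a finitely generated subgroup of $H$ containing $a$. There $\p(a)$ is generated by $[a/d]-\lambda^{1/d}$ for some $d$, and $[a]-\lambda$ is this generator times an element outside $\p(a)$. In particular, $F/O(a)$ is an injective $O(a)$-module.

\begin{lemma}\label{lem.extend}
Assume that the lines $\BQ t^ka$, $k\in\BZ$, are distinct. Let $\xi\in U$ generate a copy of the residue field in $U_{\p(a)}=O(a)\otimes_{\BR H}U$, and let $\epsilon=\pm1$. Then there is an $\BR H$-linear map $\ell:U\to F/O(a)$ with $\ell(\xi)=1/([a]-\lambda)$, such that for each $x\in U$ we have $\ell(t^kx)=0$ when $\epsilon k\ll0$.
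\end{lemma}

\begin{proof}
Write $\p=\p(a)$. By the first observation, if $0\neq f\in\BR H$, then $t^kft^{-k}$ is a unit in $O(a)$ for all but finitely many $k$.

Choose finitely many generators $x_s$ of $U$ over $\BR G$. Each is killed by an element $\sum_{j=0}^{d_s}f_{s,j}t^j$ with $f_{s,j}\in\BR H$ and $f_{s,0},f_{s,d_s}\ne0$. Take $d$ larger than all $d_s$, and let $U'$ be the $\BR H$-span of the $t^jx_s$ with $0\le j<d$. For large $|k|$, the translated relations have units as their first and last coefficients. Hence $(t^kU')_\p=(t^{k+1}U')_\p$. Let $U_\infty\subset U_\p$ be the common value of these modules for $\epsilon k\ll0$. Since $U=\sum_kt^kU'$, every $x\in U$ satisfies $t^kx\in U_\infty$ for $\epsilon k\ll0$.

The module $U'$ is finitely generated over the domain $\BR H$, so it becomes free after inverting one nonzero element $f$. Then $t^kU'$ becomes free after inverting $t^kft^{-k}$. Thus $U_\infty$ is free over $O(a)$, and the torsion element $\xi$ survives in $U_\p/U_\infty$. Send it to $1/([a]-\lambda)$, and extend over $U_\p/U_\infty$ by injectivity.
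\end{proof}

\begin{lemma}\label{lem.poles}
There are nonzero $a_1,\dots,a_m\in H$ and $\BR H$-linear maps $\ell_i:U\to F/O(a_i)$ with the following properties.
\begin{enumerate}
\item[(a)] The lines $\BQ t^ka_i$, for $1\le i\le m$ and $k\in\BZ$, are pairwise distinct.
\item[(b)] For each $x\in U$ we have $\ell_i(t^kx)=0$ when $(-1)^ik\ll0$.
\item[(c)] $\ell_i(\xi_i)=1/([a_i]-\lambda)$, and $\ell_i(t^k\xi_i)=0$ for $k\ne0$.
\item[(d)] $\ell_i$ vanishes on the image of $H_1(M\sminus\Int X_i,\mu;\BR G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Alexander polynomial of $6_2$ is $\delta=t^4-3t^3+3t^2-3t+1$. Its roots satisfy $t+t^{-1}=(3\pm\sqrt5)/2$. So $\delta$ is irreducible, with two real roots and two roots on the unit circle. Let $\mathbb F=\BQ[t]/(\delta)$.

The satellite operations of Example~\ref{ex.knots} preserve the Alexander module and the Blanchfield form. Suppose that our prime $p$ occurs in $r$ summands of $K^0$. Their classes $\eta$ span a copy of $\mathbb F^r$ in the rational Alexander module. Since these summands have the same sign, the Blanchfield form on $\mathbb F^r$ is a nonzero multiple of $\sum f_j\bar f_j$. Evaluation at a root on the unit circle shows that it has no nonzero isotropic vector. By Lemma~\ref{lem.duality}(b) for $\Gamma=\langle t\rangle$, the module $\mathbb F^r$ injects into $V$.

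If $(1+t)^it^k\in\mathbb F$ is rational, with $i,k\in\BZ$, then so is $(2+t+t^{-1})^i$. Its two real values must agree, which forces $i=0$. Comparing the absolute values of the roots of $\delta$ then gives $k=0$. Therefore all $t$-translates of all the curves $\eta_i$ in these $r$ summands span distinct lines in $V$.

On $X_i$ the map to $G$ factors through $H_1X_i$. It sends the meridian to the class $a\in H$ of $\eta_i$, based in the same way as $\xi_i$. Hence $\Delta_p([a])\xi_i=0$. The linking number of $\xi_i$ with a parallel copy can be computed inside $X_i$. It equals $b([a])$, where $b\in\BQ(t)$ represents the Blanchfield self-pairing of the generator $\xi_i$ for $J_p$. By nonsingularity, $b$ has poles at $\lambda^{\pm1}$.

Let $\mathfrak a\subset\BR H$ be the annihilator of $\xi_i\in U$. For $f,f'\in\mathfrak a$, Lemma~\ref{lem.duality}(b) gives
$$
f\,b([a])\,\bar f'\in\BR G\cap F=\BR H,
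$$
and so $f\bar f'\in\p(a)$. As this ideal is prime, $\mathfrak a$ lies in $\p(a)$ or in $\p(-a)$. Choose $a_i=\pm a$ accordingly. Then (a) holds. Moreover $\xi_i$ is nonzero in $U_{\p(a_i)}$, and it is killed by the uniformizer $\Delta_p([a])$. Lemma~\ref{lem.extend} provides $\ell_i$ satisfying (b) and the first half of (c).

Let $X'$ be any of the companion exteriors in $M$. Say that it belongs to the prime $p'$ and has meridian $a'\in H$ and curve $\xi'$. Then $t^k\xi'$ is killed by $\Delta_{p'}([t^ka'])$. This element lies in $\p(a_i)$ only if $t^ka'=ea_i$ for some $e\in\BQ$ with $\lambda^e=((p'+1)/p')^{\pm1}$. For $p'\ne p$ this is impossible, as one sees from the valuation at the larger prime. For $p'=p$, the distinctness of the lines forces $X'=X_i$ and $k=0$. In all other cases $\ell_i(t^k\xi')=0$. This completes (c).

For (d), let $M'\subset M$ be the complement of the interiors of all the $X'$. The groups $\pi_1\partial X'$ and $\pi_1X'$ have the same image in $G$. By Mayer--Vietoris, the module in (d) is generated by $H_1(M',\mu;\BR G)$ and the $\xi'$ with $X'\ne X_i$. It remains to treat the image $U''\subset U$ of $H_1(M',\mu;\BR G)$.

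The longitude of $X'$ bounds a Seifert surface which lifts to the cover. Thus $U''$ is a quotient of $H_1(M(R'),\mu;\BR G)$, where $R'$ is the connected sum of the underlying copies of $\pm R$. Since $R'$ is fibered, $U''$ is finitely generated over $\BR H$. If $y_1,\dots,y_n$ generate it, then so do $t^ky_1,\dots,t^ky_n$ for every $k$. Now (b) shows that $\ell_i(U'')=0$.
\end{proof}

\section{The residue}
\label{sec.res}

\subsection{Definition of the residue}
Put $\Omega=\bigoplus_{i=1}^mV/\BQ a_i$, and write $v_{(i)}$ for the image of $v\in V$ in the $i$-th summand. Let $\Bbbk$ be obtained from the group ring $\BR[\Omega]$ by inverting the nonzero elements of each subring $\BR[V/\BQ a_i]$.

For each $j$ choose another index $j'$ in the same block, and a linear form $y_j:V\to\BQ$ with $y_j(a_j)=1$ and $y_j(a_{j'})=0$. Put $y_{jj}=y_j$ and $y_{j'j}=-y_j$, and let $y_{ij}=0$ for all other $i$. Define characters
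$$
\psi_i:H\to\Bbbk[[z_1,\dots,z_m]]^\times,\qquad
\psi_i(v)=[v_{(i)}]\prod_j(\lambda e^{z_j})^{y_{ij}(v)} .
$$
They have the following properties.
\begin{itemize}
\item $\psi_i(a_i)=\lambda e^{z_i}$, and $\psi_i$ involves only the variables of the block of $i$.
\item For each block $B$ we have $\prod_{i\in B}\psi_i(v)=[\sum_{i\in B}v_{(i)}]$.
\item For $f\in\BR H\sminus\p(a_i)$, the constant term of $\psi_i(f)$ is a unit of $\Bbbk$.
\end{itemize}
So $\psi_i$ extends to $O(a_i)$, and it induces a map $F/O(a_i)\to\Bbbk[[z]][z_i^{-1}]/\Bbbk[[z]]$. We set
$$
\res(x_1\otimes\dots\otimes x_m)=\text{the coefficient of }(z_1\cdots z_m)^{-1}\text{ in }\prod_i\psi_i(\ell_i(x_i)).
$$
This is a well defined element of $\Bbbk$, because changing the $i$-th factor by a power series adds a term with no pole in $z_i$.

Let $\Omega'\subset\Omega$ be spanned by the vectors $\sum_{i\in B}v_{(i)}$, for all $v\in V$ and all blocks $B$. Let $\BL$ be the field of fractions of $\BR[\Omega/\Omega']$. Each $V/\BQ a_i$ injects into $\Omega/\Omega'$. Indeed, if $\sum_{j\in B}v_{(j)}$ has only one nonzero component, then $v$ lies on two distinct lines $\BQ a_j$, which is absurd. Hence there is a ring map $\Bbbk\to\BL$.

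For $\mathbf k\in\BZ^c$ let $t^{\mathbf k}$ act on $U^{\otimes m}$, by applying to all factors in each block the corresponding power of $t$. We define
$$
\Res(x)=\sum_{\mathbf k\in\BZ^c}\res(t^{\mathbf k}x)\ \in\BL .
$$
The sum is finite by Lemma~\ref{lem.poles}(b), since every block contains indices of both parities. The map $\Res$ is a product of $c$ maps $U^{\otimes l}\to\BL$, one for each block. Each of them is invariant under $t$ by construction, and under $H$ because $\prod_{i\in B}\psi_i=1$ over $\BL$. Thus $\Res$ is defined on $\Lambda_Z$.

\begin{remark}\label{rem.three}
The map $\Bbbk\to\BL$ exists because a block has at least three elements. This is the source of the hypothesis $h\ge3.5$.
\end{remark}

\subsection{An algebra of coefficients}
\label{sub.algebra}
The holonomy relations on the separate blocks are too special for the obstruction theory that follows. We therefore impose at first only one overall relation, and specialize afterwards.

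Fix $\mathbf k\in\BZ^c$, and let $k_i$ be its entry for the block of $i$. Put
$$
\Omega_{\mathbf k}=\Big\{\sum_{i=1}^m(t^{k_i}v)_{(i)}\ :\ v\in V\Big\}\subset\Omega',
$$
and let $\BL_{\mathbf k}$ be the field of fractions of $\BR[\Omega/\Omega_{\mathbf k}]$. Again $\Bbbk$ maps to $\BL_{\mathbf k}$. An element of $\Bbbk$ which vanishes in $\BL_{\mathbf k}$ also vanishes in $\BL$. Let
$$
\Phi_{\mathbf k}(x)=\sum_{j\in\BZ}\res(t^{\mathbf k+(j,\dots,j)}x)\ \in\BL_{\mathbf k}.
$$

Choose real numbers $w_i$ of sign $(-1)^i$, with total sum zero and no other vanishing subsum. For a nonempty proper subset $I\subset\{1,\dots,m\}$ let $\epsilon_I$ be the sign of $\sum_{i\in I}w_i$. With $\mathcal O=\BL_{\mathbf k}[[z]]$, and tensor products over $\mathcal O$, put
$$
E_I=\bigotimes_{i\in I}\mathcal O[z_i^{-1}]/\mathcal O,\qquad \psi_I(v)=\prod_{i\in I}\psi_i(t^{k_i}v).
$$
Let $\E_I$ be the space of sequences $x:\BZ\to E_I$ with $x(j)=0$ for $\epsilon_Ij\ll0$. For the full set $I=\{1,\dots,m\}$ we take the finitely supported sequences. The group $G$ acts by
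$$
(tx)(j)=x(j+1),\qquad ([v]x)(j)=\psi_I(t^jv)\,x(j).
$$
For disjoint $I$ and $J$, the termwise product is an equivariant map $\E_I\otimes\E_J\to\E_{I\cup J}$. This is because $\epsilon_{I\cup J}$ is one of $\epsilon_I,\epsilon_J$, while complementary sets have opposite signs. For the full set we have $\psi_I=1$. Summing the coefficients of $(z_1\cdots z_m)^{-1}$ over $j$ then gives a $G$-invariant map $\tau:\E_I\to\BL_{\mathbf k}$.

\begin{lemma}\label{lem.acyclic}
If $2\le|I|\le m-2$, then the action of $\BR G$ on $\E_I$ extends to $\K$.
\end{lemma}

\begin{proof}
Suppose that $\sum_{i\in I}(t^{k_i}v)_{(i)}=\sum_{i=1}^m(t^{k_i}v')_{(i)}$. By Lemma~\ref{lem.poles}(a), two indices outside $I$ force $v'=0$, and then two indices in $I$ force $v=0$. Hence the constant terms of the $\psi_I(v)$, $v\in H$, are nonzero multiples of distinct elements of the group $\Omega/\Omega_{\mathbf k}$. So $\psi_I$ sends every nonzero element of $\BR H$ to a unit of $\mathcal O$.

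For $0\ne f\in\BR G$, the equation $fx=y$ in $\E_I$ is therefore a triangular system for the $x(j)$, with units on the diagonal. It has exactly one solution that vanishes for $\epsilon_Ij\ll0$.
\end{proof}

Let $\A$ be the direct sum, over all nonempty words in $1,\dots,m$ without repeated letters, of $\E_I$, where $I$ is the set of letters of the word. We multiply by concatenating words and taking termwise products. The product is zero if a letter is repeated. This makes $\A$ a nilpotent associative algebra with a $G$-action. It is graded by word length, which we call the {\em weight}. By Lemma~\ref{lem.poles}(b), the formulas
$$
u_i(x)(j)=\psi_i\big(\ell_i(t^{k_i+j}x)\big),\qquad u=\sum_iu_i,
$$
define $G$-maps $u_i:U\to\E_{\{i\}}$ and $u:U\to\A_1$. We extend $u$ multiplicatively to tensors.

For $\sigma\in\Sym_m$ let $\tr_\sigma:\A\to\BL_{\mathbf k}$ be $\tau$ on the $m$ cyclic rotations of the word $\sigma(1)\cdots\sigma(m)$, and zero on all other words. It is $G$-invariant and satisfies $\tr_\sigma(xy)=\tr_\sigma(yx)$. If $\sigma$ acts on $U^{\otimes m}$ by moving the $j$-th factor to position $\sigma(j)$, the definitions give
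\begin{equation}\label{eq.trace}
\tr_\sigma u(x)=\Phi_{\mathbf k}\Big(\sigma\sum_{j=0}^{m-1}\rho^jx\Big)\qquad\text{for }x\in U^{\otimes m}.
\end{equation}

\subsection{A Chern--Simons identity}

\begin{lemma}\label{lem.CS}
The tensor $\Xi$ of \eqref{eq.theta} satisfies $\tr_\sigma u(\Xi)=0$ for every $\sigma\in\Sym_m$.
\end{lemma}

\begin{proof}
Replace $Z$ by a homotopy equivalent finite simplicial complex in which the subspaces named so far are subcomplexes. We use Sullivan's polynomial forms \cite{Su} with values in the local system $\A$. They compute twisted cohomology and its products, they extend from subcomplexes, and they obey Stokes' theorem.

For a 1-form $\theta$ put $\omega=d\theta+\theta\wedge\theta$, and abbreviate $\tr=\tr_\sigma$. Then
\begin{equation}\label{eq.CS}
\tr(\omega\wedge\omega)=d\,\tr\big(\theta\wedge d\theta+\tfrac23\,\theta\wedge\theta\wedge\theta\big).
\end{equation}
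Subscripts on $\theta$ and $\omega$ will denote weights.

Since $H_0(Z,\mu;\BR G)=0$, the map $u_i$ is a class in $H^1(Z,\mu;\E_{\{i\}})$. By Lemma~\ref{lem.poles}(d), it is represented by a closed form which vanishes on $M\sminus\Int X_i$. Let $\theta_1$ be the sum of these forms. We shall add to it terms of higher weight which vanish on $M$. The $X_i$ are disjoint, and repeated letters multiply to zero, so on $M$ we have $d\theta=\theta\wedge\theta=0$. Thus both $\omega$ and the 3-form in \eqref{eq.CS} vanish on $M$.

Suppose that $\omega$ vanishes in weights below $w$, where $2\le w\le2l$. Then $\omega_w$ is closed, by the Bianchi identity. Parallel transport assigns to a path in the $G$-cover an element $\hol\in1+\A$, which is homotopy invariant in weights below $w$. In those weights, a loop $\gamma\in N^{(j)}$ satisfies
\begin{equation}\label{eq.hol}
\hol(\gamma)=1+u(s(\gamma))+(\text{terms of weight}>2^j).
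\end{equation}
This follows by induction on $j$, since the leading term of a group commutator is the bracket of the leading terms.

Let $S$ be a closed surface in the cover, with standard generators $\alpha_k,\beta_k$. Then $\int_S\omega_w$ is the weight $w$ part of $\prod[\hol(\alpha_k),\hol(\beta_k)]$. To see this, cut $S$ open to a disk and write $\omega_w=d\nu$ there. The form $\theta-\nu$ is flat through weight $w$, so through that weight the holonomy of $\theta$ around the disk is $1+\oint\nu$. If all $\alpha_k,\beta_k$ lie in $N^{(q)}$, then by \eqref{eq.hol} their holonomies are trivial in weights below $\min(l,w)$, and we conclude that
\begin{equation}\label{eq.period}
\int_S\omega_w=\begin{cases}0& w<2l,\\ u(s(S))& w=2l.\end{cases}
\end{equation}

\smallskip
{\em Case 1: $h$ is an integer.} Here $m=4l$, and \eqref{eq.period} applies to all $L_i$ and $D_i$. By Lemmas~\ref{lem.duality}(a) and~\ref{lem.acyclic},
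$$
H^2(Z,M;\A_w)=\Hom_\K(H_2(Z;\K),\A_w),
$$
so a class is determined by its periods on these surfaces. For $w<2l$ it follows that $\omega_w=-d\theta_w$ for some $\theta_w$ vanishing on $M$, and we add $\theta_w$ to $\theta$. Inductively we arrange that $\omega$ vanishes in weights below $2l$.

Since the intersection matrix is hyperbolic, \eqref{eq.period} says that $\omega_{2l}$ is Poincar\'e dual to
$$
\sum_i\big(L_i\otimes u(s(D_i))+D_i\otimes u(s(L_i))\big).
$$
The trace sees only weight $4l$. By \eqref{eq.CS} and Stokes' theorem,
$$
0=\int_Z\tr(\omega_{2l}\wedge\omega_{2l})=2\sum_i\tr\big(u(s(L_i))\,u(s(D_i))\big)=2\tr u(\Xi).
$$

\smallskip
{\em Case 2: $h$ is not an integer.} Here $m=3l$, and we construct $\theta$ only on $Z_0$. The other boundary components of $Z_0$ are the manifolds $L_i\times S^1$, and they lift to the cover. The circle factor bounds the punctured $D_i$. So it lies in $N^{(q)}$ and, suitably oriented, has symbol $s(D_i)$. Hence all of $\pi_1(L_i\times S^1)$ maps into $N^{(q)}$.

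The exact sequence of $(Z,Z_0)$ and Lemma~\ref{lem.duality}(a) show that $H_2(Z_0;\K)$ is spanned by the surfaces $L_i\times\{1\}$ and the tori $\gamma\times S^1$, for curves $\gamma\subset L_i$. Formula \eqref{eq.period} applies to all of these. As in Case~1, we find $\theta=\theta_1+\dots+\theta_{2l-1}$ such that $\omega$ vanishes in weights below $2l$.

During this induction we can also make $\theta_w$ vanish on every $L_i\times S^1$ for $w<l$. Indeed, once the lower terms vanish there, $\theta_w$ is closed there, and its periods are zero by \eqref{eq.hol}. We subtract the differential of a suitable $0$-form vanishing on $M$, and only then go on to the next weight.

On $L_i\times S^1$ the form $\theta\wedge\theta$ now has weight at least $2l$, so $d\theta=0$ there. By \eqref{eq.hol}, the period of $\theta_l$ along a loop $\gamma$ is $u(s(\gamma))$. On $Z_0$, the form $\omega\wedge\omega$ has weight at least $4l>m$ and hence vanishes. Stokes' theorem and the cup product structure of $L_i\times S^1$ give
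$$
0=\sum_i\int_{L_i\times S^1}\tfrac23\tr(\theta_l\wedge\theta_l\wedge\theta_l)
=\pm2\sum_i\tr\big(u(s(L_i))\,u(s(D_i))\big)=\pm2\tr u(\Xi).
$$
The sign is the same for all $i$, because $L_i\cdot D_i=+1$.
\end{proof}

\subsection{Detection and vanishing}

\begin{proof}[Proof of Proposition~\ref{prop.van} (Vanishing)]
By Lemma~\ref{lem.poles}(d), $\ell_i$ kills all translates of the $\xi_j$ with $j\ne i$, and all translates of the curves in the other summands. So $\Res\Theta(\xi)=0$ for the other summands. For the chosen one, $\Theta(\xi)$ is a signed sum of permutations of $\xi_1\otimes\dots\otimes\xi_m$. Only the identity permutation contributes to $\Res$, and it occurs exactly once. By Lemma~\ref{lem.poles}(c), only $\mathbf k=0$ contributes. Since $\psi_i([a_i]-\lambda)=\lambda(e^{z_i}-1)$, we get
$$
\Res\Theta(\xi)=\lambda^{-m}\ne0 .
$$

We turn to $\Theta(Z)$. Fix $\mathbf k$ and consider the $\Sym_m$-invariant subspace
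$$
\mathcal N=\{x\in U^{\otimes m}:\Phi_{\mathbf k}(\sigma x)=0\text{ for all }\sigma\in\Sym_m\}.
$$
By Lemma~\ref{lem.CS} and \eqref{eq.trace}, it contains $\sum_{j=0}^{m-1}\rho^j\Xi=\sum_{j=0}^{l-1}\rho^j\Theta$.

We apply Lemma~\ref{lem.cyclic} of the appendix to the class of $\Theta$ in $U^{\otimes m}/\mathcal N$. Its hypothesis (i) holds because symbols are sums of balanced iterated brackets, and (ii) holds by \eqref{eq.theta}. Hypothesis (iii) holds because $\Xi$ is antisymmetric in its first two blocks. We conclude that $\Theta\in\mathcal N$, so $\Phi_{\mathbf k}(\Theta)=0$.

Now $\Phi_{\mathbf k}(\Theta)$ is the image of the element $\sum_j\res(t^{\mathbf k+(j,\dots,j)}\Theta)$ of $\Bbbk$. Since this element vanishes in $\BL_{\mathbf k}$, it vanishes in $\BL$. Summing over all $\mathbf k$ with first entry zero gives $\Res\Theta(Z)=0$.
\end{proof}

\appendix

\section{Symmetric trees are determined by their cyclic words}

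The trace in Lemma~\ref{lem.CS} sums over all rotations, including those that cut through a block. We show here that no information is lost in this sum. For $0\le j\le q$, divide $\{1,\dots,m\}$ into consecutive intervals of length $2^j$, called {\em $j$-intervals}. The $q$-intervals are the blocks.

\begin{lemma}\label{lem.cyclic}
Let $x$ be a vector in a real representation of $\Sym_m$, and assume that:
\begin{enumerate}
\item[(i)] For $j<q$, exchanging the two $j$-intervals in any $(j+1)$-interval changes the sign of $x$.
\item[(ii)] $\rho^lx=x$.
\item[(iii)] The average of $x$ over all permutations of the blocks is zero.
\end{enumerate}
If $\sum_{k=0}^{l-1}\rho^kx=0$, then $x=0$.
\end{lemma}

\begin{proof}
Let $x_j$ be the sum of the $\rho^kx$ over the multiples $k$ of $2^j$ with $0\le k<l$. Then $x_0=0$ and $x_q=x$. Suppose that $x_j=0$ for some $j<q$. This means that
$$
x_{j+1}=-\rho^{2^j}x_{j+1}.
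$$
By (i), the left side changes sign when two $j$-intervals in the same $(j+1)$-interval are exchanged. The right side therefore changes sign under the remaining exchanges of adjacent $j$-intervals. So $x_{j+1}$ is alternating in all the $j$-intervals.

A permutation of the $(j+1)$-intervals is an even permutation of the $j$-intervals. Hence $x_{j+1}$ equals its own average over the permutations of the $(j+1)$-intervals. The rotations occurring in $x_{j+1}$ are among these permutations, so this average is a multiple of the average of $x$. The latter is zero, by (i) if $j+1<q$ and by (iii) if $j+1=q$. Thus $x_{j+1}=0$, and the lemma follows by induction.
\end{proof}

\end{document}
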